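\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb}

\newcommand\sO{{\cal O}}
\newcommand\sE{{\cal E}}
\newcommand\sN{{\cal N}}
\newcommand\comp{{\mathbb C}}
\newcommand\pn[1]{{\mathbb P}^{#1}}
\def\Der{\operatorname{Der}}
\def\Fr{\operatorname{Fr}}
\newcommand\proof{\noindent{\em Proof.}\ \ }
\newcommand\qed{\hfill $\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{re}[theorem]{Remark}
\newtheorem{examp}[theorem]{Example}
\newenvironment{rem*}{\begin{re}\em}{\end{re}}
\newenvironment{example*}{\begin{examp}\em}{\end{examp}}
\newenvironment{definition*}{\begin{definition}\em}{\end{definition}}

\begin{document}

\title{The canonical degree of subvarieties\\ of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
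\maketitle

\begin{abstract}
Let $X\subset\pn n$ be a very general complex hypersurface of degree $d$, and let $S\to X$ be a generically finite morphism from a projective manifold of dimension $p$. Let $H$ be the pull-back of a hyperplane and put $s=(K_S\cdot H^{p-1})/(H^p)$. We prove that
$$\binom{s+2p+2}{p}+(p+1)(n-p-1)\geq\binom{d+p}{p}.$$
For $p=1$ this is Clemens' genus bound, and for a linear space it is the exact condition for $X$ to contain one $(d\geq3)$. For $p\geq2$ it gives positive lower bounds on Fano hypersurfaces. In particular, if $\binom{d+2}{2}>3n+6$, then $X$ contains no generically finite image of a Fano, toric, abelian or Calabi--Yau variety of dimension between $2$ and $d-3$. Both ends of this range are optimal, and $X$ contains planes as soon as $\binom{d+2}{2}\leq3n-6$. We also bound from below the number of moduli of $S$, and prove a stronger inequality for surfaces not of general type. This extends the restrictions of Beheshti and Riedl on rational surfaces from $d$ of the order of $n$ to $d$ of the order of $\sqrt n$, which is best possible. The proofs use reduction to positive characteristic, and apply to complete intersections.
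\end{abstract}

\section*{Introduction}

Let $X$ be a very general hypersurface of degree $d\geq3$ in $\pn n$. It is classical that $X$ contains a linear space of dimension $p$ if and only if
\begin{equation}\label{linear}
\binom{d+p}{p}\leq(p+1)(n-p)
\end{equation}
(see \cite{DM}). For $p=1$ the condition is $d\leq2n-3$. Clemens \cite{C} discovered that nearly the same threshold governs all the curves of $X$: a curve of degree $\delta$ and geometric genus $\gamma$ satisfies
\begin{equation}\label{Clemens}
2\gamma-2\geq(d-2n+1)\delta.
\end{equation}
It is natural to ask whether \eqref{linear} governs the subvarieties of dimension $p\geq2$ in the same way. The threshold would then be of the order of $n^{1/p}$, deep inside the Fano range $d\leq n$.

This question arises in the study of rationally connected manifolds. The quasi-lines of \cite{BBI} and the special rational curves of B\u adescu and Beltrametti \cite{BB} are the rational curves whose normal bundles are those of a line in projective space and of a conic on a quadric. They are plentiful: by \cite{IN} every rationally connected manifold contains a quasi-line after blowing up. Behind these works lies the problem of deciding whether such manifolds are unirational. A unirational manifold is covered by rational subvarieties of every dimension, so one has to pass from curves to surfaces and beyond (see \cite{BS}, \cite{BR}, \cite{DJR}). Fano hypersurfaces are the standard test case.

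Let $f\colon S\to X$ be a generically finite morphism from a projective manifold of dimension $p$, let $H=f^*\sO_X(1)$, and put
$$s=\frac{(K_S\cdot H^{p-1})}{(H^p)}.$$
Ein \cite{E} extended \eqref{Clemens} to $s\geq d-2n+p$. His result was refined by Voisin \cite{V}, Pacienza \cite{P} and Clemens--Ran \cite{CR}; see \cite{BP} and \cite{LZ} for recent work in large degree. These arguments construct sections of twists of $K_S$. They give no positive bound on a Fano hypersurface, which contains uniruled subvarieties of all dimensions. In the Fano range the closest earlier work is that of Beheshti and Riedl \cite{BR}, Theorem 1.2, which follows \cite{BS}. For $n$ large and $d\geq\lambda n$, with $\lambda>\frac32(2-\sqrt2)\approx0.88$ fixed, they exclude the rational surfaces of a given family, and those with $s$ below a given constant. They have better constants for particular surfaces.

Our main result, Theorem \ref{Main} below, answers the question. It states that
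\begin{equation}\label{intro}
\binom{s+2p+2}{p}+(p+1)(n-p-1)\geq\binom{d+p}{p},
\end{equation}
the first term being read as a polynomial in $s$. For $p=1$ this is \eqref{Clemens}. For a linear space we have $s=-p-1$, and it is \eqref{linear}. A linear section of $X$ has $s=d-p-2$, which makes the two binomial coefficients equal. Thus, when $n$ is small compared with $d^{p-1}$, no subvariety of dimension $p$ has $s$ appreciably smaller than a linear section (Corollary \ref{sections}). For instance, if $d=n$ every surface in $X$ has $s>d-7$. Another consequence is a gap in the dimensions of the subvarieties with $s\leq0$: if $\binom{d+2}{2}>3n+6$, there are none with $2\leq p\leq d-3$ (Corollary \ref{gap}).

The same method bounds the number of moduli of $S$. By Theorem \ref{Moduli}, this number is at least $\binom{d+p}{p}-(p+1)(n+\frac p2)$. In particular, a rigid variety can map generically finitely to $X$ only if \eqref{linear} holds with $n$ replaced by $n+\frac32p$. For surfaces not of general type, Theorem \ref{Surfaces} gives a lower bound for $s$ which is quadratic in $d$. Together these extend both statements of \cite{BR} to $d$ of the order of $\sqrt n$; below that order $X$ contains planes. Section 4 collects examples showing how sharp the results are.

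As in \cite{C}, \cite{E} and \cite{V}, the deformations of $X$ provide sections of the normal sheaf of $f$. The new step is Theorem \ref{Key}, which bounds the number of such sections independently of the degree $(H^p)$. Its proof twists by the Ulrich bundles on projective space of Eisenbud and Schreyer \cite{ES} after a Frobenius pull-back. This combination was introduced by Ma \cite{M}, and developed in \cite{IMW}, to construct lim Ulrich sequences. We prove directly what we need of it.

We do not solve the unirationality problem. Our bounds allow rational surfaces with many exceptional curves, and Corollary \ref{param} shows that a unirational parametrization, if one exists, must contain such surfaces.

The ground field is $\comp$, except where another is specified. Manifolds are connected, and we identify line bundles with divisor classes.

\section{General results}\label{General}

Fix an integer $p\geq1$ and put
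$$\beta(t)=\binom{t+p}{p}=\frac{(t+1)(t+2)\cdots(t+p)}{p!}.$$
This function is strictly increasing and convex for $t\geq-1$. In this section $k$ is an algebraically closed field, $S$ is a smooth irreducible projective variety of dimension $p$ over $k$, and $g\colon S\to\pn p$ is a surjective morphism. We write $H=g^*\sO_{\pn p}(1)$ and $N=\deg g=(H^p)$. For a line bundle $L$ on $S$ we put
$$\mu(L)=\frac{(L\cdot H^{p-1})}{N}.$$
An open subset of $S$ is called {\em large} if its complement has codimension $\geq2$.

\begin{definition*}\label{carried}
Let $W$ be a subspace of $\bigoplus_{j=1}^cH^0(\pn p,\sO(d_j))$. We say that $W$ is {\em carried} by line bundles $L_1,\ldots,L_r$ on $S$ if there exist a large open subset $U$, a vector bundle $\sN$ on $U$, and a homomorphism $u\colon\sN\to\bigoplus_jH^{d_j}|U$, such that:
\begin{enumerate}
\item[i)] $\sN$ has a filtration by subbundles with successive quotients $L_1|U,\ldots,L_r|U$;
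\item[ii)] for every $w\in W$, the section $g^*w$ is the image under $u$ of a section of $\sN$ on $U$.
\end{enumerate}
\end{definition*}

The obvious estimate $\dim W\leq\sum_ih^0(L_i)$ has a right-hand side which may grow with $N$. We are going to remove this dependence.

Let $Y=(\pn1)^p$, and let $\rho\colon Y\to\pn p$ be the quotient by the symmetric group. It is finite and flat, and $\rho^*\sO(1)=\sO(1,\ldots,1)$. The fibres of the projection which forgets the $m$-th factor are the {\em lines of the $m$-th ruling} of $Y$. They are mapped isomorphically onto lines of $\pn p$, and all the rulings give the same family of lines.

The sheaf $g_*\sO_S$ is torsion-free of rank $N$. Choose $a\geq1$ and sections $e_1,\ldots,e_N$ of $H^a$ which define an injection
\begin{equation}\label{inj}
\sO_{\pn p}^{\oplus N}\hookrightarrow g_*(H^a).
\end{equation}
For every integer $q\geq1$ put
$$M_q=\sO_Y(q-1,2q-1,\ldots,pq-1),\qquad G_q=H^a\otimes g^*\rho_*M_q.$$
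Then $G_q$ is a vector bundle on $S$. For every line bundle $L$ on $S$ the projection formula gives
\begin{equation}\label{proj}
H^0(S,L\otimes G_q)=H^0\big(Y,\rho^*g_*(L\otimes H^a)\otimes M_q\big).
\end{equation}

\begin{lemma}\label{Lower}
Assume that $k$ has characteristic $\ell>0$ and that $q$ is a power of $\ell$. If $W$ is carried by $L_1,\ldots,L_r$, then
$$N\,p!\,q^p\dim W\leq\sum_{i=1}^rh^0(S,L_i^q\otimes G_q).$$
\end{lemma}

\proof In affine coordinates $y_1,\ldots,y_p$ on $Y$, the map $\rho$ is given by the elementary symmetric polynomials $\epsilon_1,\ldots,\epsilon_p$. The $p!\,q^p$ monomials
$$y^\gamma=y_1^{\gamma_1}\cdots y_p^{\gamma_p},\qquad0\leq\gamma_m<mq,$$
form a basis of $H^0(Y,M_q)$. They also form a basis of $k[y_1,\ldots,y_p]$ as a module over $A=k[\epsilon_1^q,\ldots,\epsilon_p^q]$. For $q=1$ this is Artin's basis over the ring of symmetric polynomials (\cite{Ar}, II.G). In general, $\epsilon_m^q$ is the $m$-th elementary symmetric polynomial in $y_1^q,\ldots,y_p^q$. So we apply the case $q=1$ to these variables, and use that the monomials with all exponents $<q$ form a basis of $k[y_1,\ldots,y_p]$ over $k[y_1^q,\ldots,y_p^q]$.

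Let $w_1,\ldots,w_h$ be a basis of $W$, and let $w_i^q$ be obtained by raising each component of $w_i$ to the $q$-th power. The $w_i^q$ are linearly independent because $k$ is perfect. In affine coordinates their components belong to $A$. Therefore the products $y^\gamma\rho^*(w_i^q)$ are linearly independent in
$$\bigoplus_jH^0\big(Y,M_q\otimes\rho^*\sO(qd_j)\big).$$
By \eqref{inj}, \eqref{proj} and the flatness of $\rho$, the direct sum of $N$ copies of this space embeds in $\bigoplus_jH^0(S,H^{qd_j}\otimes G_q)$. It follows that the $N\,p!\,q^ph$ sections
\begin{equation}\label{indep}
g^*(w_i^q)\otimes e_\alpha\otimes y^\gamma
\end{equation}
are linearly independent.

Now choose $v_i\in H^0(U,\sN)$ with $u(v_i)=g^*w_i$, and let $\Fr\colon U\to U$ be the $q$-th power Frobenius. The homomorphism $\Fr^*u\colon\Fr^*\sN\to\bigoplus_jH^{qd_j}$ sends $\Fr^*v_i$ to $g^*(w_i^q)$. Hence the sections \eqref{indep} are images of sections of $\Fr^*\sN\otimes G_q$ on $U$, and
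$$N\,p!\,q^ph\leq h^0(U,\Fr^*\sN\otimes G_q).$$
The bundle $\Fr^*\sN\otimes G_q$ has a filtration with quotients $L_i^q\otimes G_q$. These have the same sections on $U$ as on $S$, since $U$ is large. \qed

\begin{lemma}\label{Grid}
Let $\sE$ be a torsion-free coherent sheaf of rank $N$ on $Y$, and let $b_1,\ldots,b_p$ be positive integers. Assume that $H^0(\Lambda,(\sE|\Lambda)(-b_m))=0$ for every $m$ and for a general line $\Lambda$ of the $m$-th ruling. Then $h^0(Y,\sE)\leq Nb_1\cdots b_p$.
\end{lemma}

\proof The sheaf $\sE$ is locally free in codimension one. So there is a dense open subset $Y^0\subset Y$ such that, on each of the $p$ lines through any point of $Y^0$, the sheaf $\sE$ is locally free and the assumed vanishing holds. Choose subsets $A_m\subset\pn1$ of cardinality $b_m$ with $A_1\times\cdots\times A_p\subset Y^0$; a general choice will do. It suffices to show that a section $v$ of $\sE$ which vanishes at these $b_1\cdots b_p$ points is zero.

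We prove by induction on $m$ that $v$ vanishes at every point of
$$Y^0\cap\big((\pn1)^m\times A_{m+1}\times\cdots\times A_p\big).$$
For $m=0$ this is the hypothesis. Let $m\geq1$, fix $z\in A_{m+1}\times\cdots\times A_p$, and let $y\in(\pn1)^{m-1}$ be general. The $b_m$ points $(y,t,z)$ with $t\in A_m$ lie in $Y^0$, so $v$ vanishes at them by induction. Hence $v$ vanishes on the line $\{y\}\times\pn1\times\{z\}$. Such lines are dense in $(\pn1)^m\times\{z\}$, which gives the inductive step. For $m=p$ we get $v|Y^0=0$, so $v=0$. \qed

We call a line $\Lambda\subset\pn p$ {\em good} if $g$ is finite over a neighbourhood of $\Lambda$ and $g^{-1}(\Lambda)$ is a smooth irreducible curve. Since $g$ is flat wherever it is finite, this is an open condition on $\Lambda$.

\begin{lemma}\label{Upper}
Assume that some line of a ruling of $Y$ is mapped by $\rho$ to a good line. If $\mu(L)\geq0$, then
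$$h^0(S,L^q\otimes G_q)\leq N\prod_{m=1}^p\big(q(\mu(L)+m)+a\big).$$
\end{lemma}

\proof The sheaf $\sE=\rho^*g_*(L^q\otimes H^a)\otimes M_q$ is torsion-free of rank $N$. A general line $\Lambda$ of the $m$-th ruling is mapped to a good line. Put $C=g^{-1}(\rho(\Lambda))$, an irreducible curve of class $H^{p-1}$. For every integer $b$ we have
$$H^0(\Lambda,(\sE|\Lambda)(-b))=H^0(C,L^q\otimes H^{a+mq-1-b}|C).$$
The line bundle on the right has degree $N(q(\mu(L)+m)+a-1-b)$, which is negative for $b=\lfloor q(\mu(L)+m)\rfloor+a$. The assertion follows from \eqref{proj} and Lemma \ref{Grid}. \qed

\begin{theorem}\label{Key}
Let $k=\comp$. If $W$ is carried by line bundles $L_1,\ldots,L_r$ with $\mu(L_i)\geq0$, then
$$\dim W\leq\sum_{i=1}^r\beta(\mu(L_i)).$$
\end{theorem}

\proof The locus of $\pn p$ over which $g$ is not finite has codimension $\geq2$. By Bertini's theorem a general line is therefore good. After a general change of coordinates in $\pn p$ we may assume that the hypothesis of Lemma \ref{Upper} holds.

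Consider the following data: $S$, $g$, the $L_i$, the objects $U$, $\sN$, $u$ and the filtration of Definition \ref{carried}, a basis of $W$ together with liftings to $\sN$, the sections $e_\alpha$, and the good line. They are all defined over a finitely generated subring $R\subset\comp$. After inverting an element of $R$, the geometric fibres over closed points of ${\rm Spec}(R)$ have the following properties. The variety $S$ is smooth and irreducible, $U$ is large, the basis of $W$ remains independent, \eqref{inj} remains injective, the line remains good, and the numbers $N$ and $\mu(L_i)$ are unchanged.

Fix such a fibre, of characteristic $\ell>0$. For every power $q$ of $\ell$, Lemmas \ref{Lower} and \ref{Upper} give
$$N\,p!\,q^p\dim W\leq N\sum_{i=1}^r\prod_{m=1}^p\big(q(\mu(L_i)+m)+a\big).$$
The integer $a$ does not depend on $q$. Divide by $N\,p!\,q^p$ and let $q$ tend to infinity. \qed

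\begin{rem*}
Frobenius serves only to make the twist $H^a$ negligible. An Ulrich sheaf on $S$ would do the same in characteristic zero, but such sheaves need not exist (see \cite{An}).
\end{rem*}

\section{The canonical degree}\label{Canonical}

Let $X\subset\pn n$ be defined by forms $F_1,\ldots,F_c$ of degrees $d_1,\ldots,d_c\geq1$, with $1\leq c<n$. We say that $X$ is {\em very general} over a countable subfield $k_0\subset\comp$ if the coefficients of the $F_j$ are algebraically independent over $k_0$. This excludes countably many hypersurfaces in the space of coefficients. When $k_0$ is not mentioned it is $\mathbb Q$.

Let $f\colon S\to X$ be a morphism from a projective manifold of dimension $p\geq1$, generically finite onto its image, and let $H=f^*\sO_X(1)$. Choose linear forms $z_0,\ldots,z_p$ with no common zero on $f(S)$. They define a surjective morphism $g\colon S\to\pn p$ with $g^*\sO(1)=H$, so the notation of Section \ref{General} applies. We put
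$$s=\mu(K_S),\qquad\nu_p=\sum_{j=1}^c\binom{d_j+p}{p},\qquad V=\bigoplus_{j=1}^cH^0(\pn n,\sO(d_j)).$$
The tuples of forms in $z_0,\ldots,z_p$ make up a subspace $V_0\subset V$ of dimension $\nu_p$, which we identify with $\bigoplus_jH^0(\pn p,\sO(d_j))$.

The pull-back of the Euler sequence presents $T=f^*T_{\pn n}$ as a quotient of $H^{\oplus n+1}$. The partial derivatives of the $F_j$ define a homomorphism
$$dF\colon T\to\bigoplus_jH^{d_j}.$$
It vanishes on the image of $T_S$, so it factors through the normal sheaf $N_f=T/T_S$.

The next lemma is the usual first-order deformation argument, expressed by means of derivations.

\begin{lemma}\label{Deform}
Assume that $X$ is very general over $k_0$.
\begin{enumerate}
\item[\em i)] For every $G\in V$, the section $f^*G$ is the image under $dF$ of a global section of $N_f$.
\item[\em ii)] Assume that $S$ is defined over a field $k_1$, where $k_0\subset k_1\subset\comp$ and $k_1$ has transcendence degree $\leq b$ over $k_0$. Then the elements $G\in V$ such that $f^*G$ is the image of a global section of $T$ form a subspace of codimension $\leq b$.
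\end{enumerate}
\end{lemma}

\proof For $\delta\in\Der_{k_0}(\comp)$ let $\delta F\in V$ be obtained by applying $\delta$ to the coefficients of $F_1,\ldots,F_c$. The map $\delta\mapsto\delta F$ is $\comp$-linear. It is surjective, since a derivation can be prescribed arbitrarily on a transcendence basis.

Locally $S$ is \'etale over an affine space, so $\delta$ extends locally to a derivation $D$ of $\sO_S$. In a local trivialization of $H$ write $f=(\xi_0:\cdots:\xi_n)$. Multiplying $\xi$ by a unit $\lambda$ replaces the vector $D\xi$ by $\lambda D\xi+(D\lambda)\xi$. Thus $-D\xi$ defines a local section $v_D$ of $T$ which does not depend on the trivialization. Applying $D$ to the identity $F_j(\xi)=0$ gives
$$(\delta F_j)(\xi)+\sum_i\frac{\partial F_j}{\partial x_i}(\xi)\,D\xi_i=0,$$
that is, $dF(v_D)=f^*(\delta F)$.

i) Two extensions of $\delta$ differ by a vector field on $S$. So the $v_D$ glue to a global section of $N_f$.

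ii) Write $S=S_1\times_{k_1}\comp$. If $\delta$ vanishes on $k_1$, then $D=1\otimes\delta$ is a global extension, and $v_D$ is a global section of $T$. Such derivations form a subspace of codimension $\leq b$ in $\Der_{k_0}(\comp)$. \qed

\begin{lemma}\label{Filter}
Let $\sN$ be a torsion-free quotient of $H^{\oplus n+1}$ of rank $r\geq1$, and put $Q=\det\sN\otimes H^{1-r}$. Then $\mu(Q)\geq1$, and on a large open subset there is an exact sequence of vector bundles
$$0\to H^{\oplus r-1}\to\sN\to Q\to0.$$
\end{lemma}

\proof On a large open subset $\sN\otimes H^{-1}$ is a globally generated vector bundle of rank $r$. General sections $v_1,\ldots,v_{r-1}$ of it are pointwise independent outside a subset of codimension $\geq2$. This gives the exact sequence. The line bundle $Q\otimes H^{-1}$ has a non-zero section and $H$ is nef, whence $\mu(Q)\geq1$. \qed

We can now prove the main result.

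\begin{theorem}\label{Main}
Let $X\subset\pn n$ be a very general complete intersection of type $(d_1,\ldots,d_c)$, and let $f\colon S\to X$ be a generically finite morphism from a projective manifold of dimension $p\geq1$. Then $s\geq-p-1$ and
$$\sum_{j=1}^c\binom{d_j+p}{p}\leq(p+1)(n-p-1)+\binom{s+2p+2}{p}.$$
\end{theorem}

\proof Let $\sN$ be the quotient of $N_f$ by its torsion. Since $T_S\to T$ is injective, $\sN$ has rank $n-p$ and
$$\det\sN=K_S+(n+1)H-B,$$
where $B$ is the effective divisor determined by the torsion. The map $dF$ factors through $\sN$. By Lemma \ref{Deform}, i) and Lemma \ref{Filter}, the space $V_0$ is carried by $n-p-1$ copies of $H$ together with the line bundle
\begin{equation}\label{Q}
Q=K_S+(p+2)H-B.
\end{equation}
We have $1\leq\mu(Q)\leq s+p+2$. Theorem \ref{Key} now gives
$$\nu_p\leq(n-p-1)\beta(1)+\beta(s+p+2),$$
which is the assertion. \qed

\begin{theorem}\label{Moduli}
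Let $X\subset\pn n$ be a complete intersection of type $(d_1,\ldots,d_c)$, very general over $k_0$. Let $S$ be a projective variety of dimension $p\geq1$, defined over a subfield of $\comp$ of transcendence degree $\leq b$ over $k_0$. If there is a generically finite morphism $S\to X$, then
$$\sum_{j=1}^c\binom{d_j+p}{p}\leq(p+1)\Big(n+\frac p2\Big)+b.$$
\end{theorem}

\proof Replacing $S$ by a resolution defined over the algebraic closure of the given field, we may assume that $S$ is smooth. Apply Lemma \ref{Filter} to $\sN=T$; here $r=n$ and $Q=H^2$. By Lemma \ref{Deform}, ii), a subspace of $V_0$ of dimension $\geq\nu_p-b$ is carried by $n-1$ copies of $H$ together with $H^2$. By Theorem \ref{Key},
$$\nu_p-b\leq(n-1)(p+1)+\binom{p+2}{2}=(p+1)\Big(n+\frac p2\Big).$$
\qed

\begin{rem*}
The morphism in Theorem \ref{Moduli} need not be defined over the smaller field, and its degree is arbitrary. The theorem applies to all the members of a family of varieties over a base of dimension $b$, taking for $k_0$ a countable field of definition of the family. With $b=0$ it applies to every variety defined over $\overline{\mathbb Q}$.
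\end{rem*}

For the rest of this section $X$ is a very general hypersurface of degree $d$.

\begin{corollary}\label{sections}
Put $\eta=(p+1)(n-p-1)\big/\binom{d+p-1}{p-1}$. If $\eta\leq1$, then $s\geq d-p-2-\eta$.
\end{corollary}

\proof By convexity,
$$\beta(d)-\beta(d-\eta)\geq\eta\big(\beta(d)-\beta(d-1)\big)=\eta\binom{d+p-1}{p-1}=(p+1)(n-p-1).$$
So Theorem \ref{Main} gives $\beta(s+p+2)\geq\beta(d-\eta)$. \qed

\begin{corollary}\label{gap}
Assume that $\binom{d+2}{2}>3n+6$ and $2\leq p\leq d-3$. Then $s>0$. Consequently $X$ admits no generically finite morphism from a normal projective variety $Z$ of dimension $p$ such that $-mK_Z$ is effective for some $m>0$. This excludes toric, Fano, abelian and Calabi--Yau varieties.
\end{corollary}

\proof Put $\nu=\binom{d+2}{2}$ and $\Delta_p=\binom{d+p}{p}-\binom{2p+2}{p}$. If $s\leq0$, Theorem \ref{Main} gives
$$\frac{\Delta_p}{p+1}\leq n-p-1\leq n-3<\frac{\nu-15}{3}.$$
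We show that this is impossible. For $p=2$ the two extreme terms are equal. If $p\geq3$, then $d\geq6$, so $\nu\geq28$ and $\binom{d+3}{3}\geq3\nu$. For $p=3$ it follows that
$$\frac{\Delta_3}{4}\geq\frac{3\nu-56}{4}\geq\frac{\nu-15}{3}.$$
Let $p\geq4$. Since $p+2\leq d-1$, we have $\Delta_p\geq\beta(d)-\beta(d-1)=\binom{d+p-1}{p-1}$. The quotient $\binom{d+p-1}{p-1}/(p+1)$ increases with $p$, so
$$\frac{\Delta_p}{p+1}\geq\frac15\binom{d+3}{3}\geq\frac{3\nu}{5}>\frac{\nu-15}{3}.$$

For the second assertion let $S\to Z$ be a resolution. Its exceptional divisors have intersection number zero with $H^{p-1}$. Hence $(K_S\cdot H^{p-1})=(K_Z\cdot H^{p-1})\leq0$. \qed

\section{The case of surfaces}\label{SectionSurfaces}

In this section $X$ is a very general complete intersection, $p=2$ and $\nu=\nu_2$. Theorem \ref{Main} reads
\begin{equation}\label{two}
\Big(s+\frac{11}{2}\Big)^2\geq2\nu-6n+\frac{73}{4},\qquad s\geq-3.
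\end{equation}
In particular $s\geq0$ if $\nu\geq3n+6$. For a hypersurface this lower bound is linear in $d$, as it must be because of the linear sections. For surfaces not of general type it can be made quadratic.

\begin{theorem}\label{Surfaces}
Assume that $\nu\geq3n+6$. Let $f\colon S\to X$ be a generically finite morphism from a smooth projective surface which is not of general type. Then
$$(K_S\cdot H)\geq\frac{2}{11}(\nu-3n-6)\,(H^2).$$
\end{theorem}

\proof By the classification of surfaces, $S$ contains a smooth irreducible curve $\Gamma$ with $(\Gamma^2)\geq0$ and $(K_S\cdot\Gamma)\leq0$. Indeed, if the Kodaira dimension is $-\infty$, $0$ or $1$, take respectively the pull-back of a general line or ruling, of a general hyperplane section, or of a general elliptic fibre of a minimal model.

The map $\rho\colon Y\to\pn2$ is a double cover branched along a conic. Choose general coordinates in $\pn2$, as in the proof of Theorem \ref{Key}. By Bertini's theorem the pull-back of the conic to $S$ is smooth. So $S'=S\times_{\pn2}Y$ is a smooth irreducible surface, and $\pi\colon S'\to S$ is a double cover. Let $A_1$ and $A_2$ be the pull-backs of $\sO(1,0)$ and $\sO(0,1)$ to $S'$, and put $K=\pi^*K_S$. The involution of $S'$ interchanges $A_1$ and $A_2$, and $\pi^*H=A_1+A_2$. Therefore
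$$(A_i^2)=0,\qquad(A_1\cdot A_2)=N,\qquad(K\cdot A_i)=sN.$$
Let $C$ be a smooth irreducible member of $|5A_1+6A_2|$. Then $(C^2)=60N$ and $(K\cdot C)=11sN$.

Reduce to characteristic $\ell>0$ as in the proof of Theorem \ref{Key}, adding $B$, $\Gamma$, $S'$ and $C$ to the data. The space $V_0$ is carried by $n-3$ copies of $H$ together with the line bundle $Q=K_S+4H-B$ of \eqref{Q}. Lemmas \ref{Lower} and \ref{Upper} give, for $q$ a power of $\ell$,
\begin{equation}\label{count}
2Nq^2\nu\leq6(n-3)Nq^2+h^0(S,Q^q\otimes G_q)+O(q).
\end{equation}
By flat base change, $G_q=\pi_*\sO_{S'}(qA_1+2qA_2+E)$, where $E=(a-1)\pi^*H$. Since $B$ is effective,
$$h^0(S,Q^q\otimes G_q)\leq h^0(S',qK+qC+E).$$
Removing the copies of $C$ one at a time, we get
$$h^0(S',qK+qC+E)\leq h^0(S',qK+E)+\sum_{i=1}^qh^0\big(C,(qK+iC+E)|C\big).$$
The class $\pi^*\Gamma$ is nef and not numerically trivial, and $(K\cdot\pi^*\Gamma)\leq0$. So $K$ is not big, and the first term on the right is $o(q^2)$. The $i$-th line bundle in the sum has degree $11sNq+60Ni+(E\cdot C)$, which is positive because $s\geq0$. The dimension of its space of sections is at most its degree plus one. Thus
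$$h^0(S,Q^q\otimes G_q)\leq(11s+30)Nq^2+o(q^2).$$
Substituting in \eqref{count} and letting $q$ tend to infinity gives $2\nu\leq6n+12+11s$. \qed

\begin{corollary}\label{rational}
Assume that $\nu>3n+6$, and put $\sigma=\frac2{11}(\nu-3n-6)$. Let $f\colon S\to X$ be a generically finite morphism from a smooth projective surface.
\begin{enumerate}
\item[\em i)] If $S$ is rational, its Picard number is at least $\frac12(\nu-3n-1)$.
\item[\em ii)] If $S$ is a $\pn1$-bundle over a curve of genus $\gamma$, and $H$ has degree $e$ on the fibres, then $2\gamma-2>\sigma(H^2)/e$. In particular $\gamma\geq2$.
\end{enumerate}
\end{corollary}

\proof i) A rational surface of Picard number $r$ is obtained from $\pn2$ or from a Hirzebruch surface by at most $r-1$ point blow-ups. So it is defined over a field of transcendence degree $\leq2(r-1)$ over $\mathbb Q$. Theorem \ref{Moduli} gives $\nu\leq3(n+1)+2(r-1)$.

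ii) On such a surface $(K_S\cdot H)=(2\gamma-2)e-(H^2)/e$. Apply Theorem \ref{Surfaces}. \qed

\begin{corollary}\label{param}
With $\nu$ and $\sigma$ as in Corollary {\em\ref{rational}}, let $\Phi\colon\pn m\dashrightarrow X$ be a rational map whose image has dimension $\geq2$, given by forms of degree $e$ without common factor. Let $m_1,\ldots,m_t$ be the multiplicities of the base points, including infinitely near ones, of its restriction to a general plane. Then
$$\sum m_i\geq3e+\sigma\Big(e^2-\sum m_i^2\Big)\qquad\text{and}\qquad\sum m_i^2>\frac{\sigma}{1+\sigma}\,e^2.$$
In particular the base locus of $\Phi$ has codimension exactly $2$.
\end{corollary}

\proof Blow up the base points of the plane. The resulting surface maps generically finitely to $X$, with $(K_S\cdot H)=\sum m_i-3e$ and $(H^2)=e^2-\sum m_i^2$. The first inequality is Theorem \ref{Surfaces}. The second follows from it because $\sum m_i^2\geq\sum m_i$. \qed

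\begin{rem*}\label{quasiplane}
The theorem of \cite{IN} on the existence of quasi-lines has no analogue in dimension two. Assume that $\nu>3n+6$ and $\dim X\geq3$, and let $X'\to X$ be a birational morphism from a projective manifold. Then $X'$ contains no $\pn2$ whose normal bundle is a direct sum of copies of $\sO_{\pn2}(1)$. Indeed, the deformations of such a plane would be planes covering an open subset of $X'$. A general one would map to $X$ non-constantly, hence finitely, contradicting \eqref{two}.
\end{rem*}

\section{Examples in higher dimension}\label{Examples}

In the following examples $X$ is a very general hypersurface of degree $d\geq3$ in $\pn n$.

\begin{example*}\label{ExLinear}
If \eqref{linear} is an equality, then $X$ contains a linear space $S=\pn p$, and the inequality of Theorem \ref{Main} is an equality for it. This happens for instance for the planes of a quartic in $\pn7$. For $p=2$, condition \eqref{linear} is $\binom{d+2}{2}\leq3n-6$. So the hypothesis $\binom{d+2}{2}>3n+6$ of Corollaries \ref{gap}, \ref{rational} and \ref{param} is optimal up to the additive constant.
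\end{example*}

\begin{example*}\label{ExSections}
The intersection of $X$ with a general $\pn{p+1}$ has $s=d-p-2$. Thus Corollary \ref{sections} is sharp up to the term $\eta$, and Theorem \ref{Main} is an equality for $S=X$. If $X$ is Fano, it contains lines and its linear sections of dimension $d-2$ have trivial canonical bundle. So neither end of the range $2\leq p\leq d-3$ in Corollary \ref{gap} can be improved.
\end{example*}

\begin{example*}\label{ExCones}
Let $d\leq n-2$. The lines of $X$ through a general point are parametrized by a smooth complete intersection of type $(2,3,\ldots,d)$ in $\pn{n-2}$. A general curve section $C\subset\pn d$ of it has genus $\gamma$, where
$$2\gamma-2=\Big(\binom d2-2\Big)\deg C.$$
The cone over $C$ lies in $X$, and its resolution is a ruled surface with $s=\binom d2-3$. When $n$ is small compared with $d^2$, the lower bound of Theorem \ref{Surfaces} is about $d^2/11$. It therefore has the right order.
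\end{example*}

\begin{example*}\label{ExIndexOne}
Let $d=n\geq6$, so that $X$ is Fano of index one. The right-hand side of \eqref{two} is $(n-\frac32)^2+18$, so every surface in $X$ has $s>n-7$. For $p\geq3$ the number $\eta$ of Corollary \ref{sections} is at most
$$\frac{8(n-4)}{(n+1)(n+2)}<\min\Big\{1,\frac8n\Big\}.$$
Hence $s>n-p-2-8/n$, whereas Ein's bound is $s\geq p-n$. By Corollary \ref{gap} and Example \ref{ExSections}, subvarieties with $s\leq0$ occur exactly in the dimensions $1$, $n-2$ and $n-1$.
\end{example*}

\begin{example*}\label{ExSpecial}
Let $n=2d-1$. A general hyperplane section of $X$ contains conics which are quasi-lines in it, by \cite{BH}. By \cite{BB}, Lemma 4.1, their normal bundle in $X$ is $\sO_{\pn1}(2)\oplus\sO_{\pn1}(1)^{\oplus n-3}$. So $X$ carries special rational curves in the sense of \cite{BB}; for $d=3$ this is the cubic fourfold considered there. For $d\geq10$ we have $\binom{d+2}{2}>3n+6$. These manifolds therefore carry special rational curves, but contain no generically finite image of a Fano or toric variety of dimension between $2$ and $d-3$.
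\end{example*}

{\small\begin{thebibliography}{999}

\bibitem{An}
C. Anghel, Smooth counterexamples to the Eisenbud--Schreyer--Weyman Ulrich existence problem, arXiv:2609.02718.

\bibitem{Ar}
E. Artin, \textit{Galois Theory}, Notre Dame Mathematical Lectures \textbf{2}, second edition (1944).

\bibitem{BB}
L. B\u adescu and M.C. Beltrametti, Projective manifolds containing special curves, arXiv:math/0702148.

\bibitem{BBI}
L. B\u adescu, M.C. Beltrametti and P. Ionescu, Almost-lines and quasi-lines on projective manifolds, \textit{Complex Analysis and Algebraic Geometry}, de Gruyter (2000), pp. 1--27.

\bibitem{BP}
F. Bastianelli and G. Pacienza, Subvarieties of complete intersections of large degree, arXiv:2602.13083.

\bibitem{BR}
R. Beheshti and E. Riedl, Restrictions on rational surfaces lying in very general hypersurfaces, Forum Math. Sigma \textbf{10} (2022), arXiv:2107.13584.

\bibitem{BS}
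R. Beheshti and J.M. Starr, Rational surfaces in index-one Fano hypersurfaces, J. Algebraic Geom. \textbf{17} (2008), 255--274.

\bibitem{BH}
L. Bonavero and A. H\"oring, Counting conics in complete intersections, arXiv:0804.1627.

\bibitem{C}
H. Clemens, Curves on generic hypersurfaces, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 629--636.

\bibitem{CR}
H. Clemens and Z. Ran, Twisted genus bounds for subvarieties of generic hypersurfaces, Amer. J. Math. \textbf{126} (2004), 89--120.

\bibitem{DM}
O. Debarre and L. Manivel, Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem{DJR}
J. Diller, L. Ji and E. Riedl, Nonexistence of degree two rational multisections of conic bundles over the plane, arXiv:2609.00185.

\bibitem{E}
L. Ein, Subvarieties of generic complete intersections, Invent. Math. \textbf{94} (1988), 163--169; II, Math. Ann. \textbf{289} (1991), 465--471.

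\bibitem{ES}
D. Eisenbud and F.-O. Schreyer, Betti numbers of graded modules and cohomology of vector bundles, J. Amer. Math. Soc. \textbf{22} (2009), 859--888.

\bibitem{IN}
P. Ionescu and D. Naie, Rationality properties of manifolds containing quasi-lines, Intern. J. Math. \textbf{14} (2003), 1053--1080.

\bibitem{IMW}
S.B. Iyengar, L. Ma and M.E. Walker, Lim Ulrich sequences and Boij--S\"oderberg cones, arXiv:2209.03498.

\bibitem{LZ}
S. Lou and J. Zhao, Algebraic hyperbolicity of very general hypersurfaces in projective spaces, arXiv:2609.15628.

\bibitem{M}
L. Ma, Lim Ulrich sequences and Lech's conjecture, Invent. Math. \textbf{231} (2023), 407--429.

\bibitem{P}
G. Pacienza, Subvarieties of general type on a general projective hypersurface, Trans. Amer. Math. Soc. \textbf{356} (2004), 2649--2661.

\bibitem{V}
C. Voisin, On a conjecture of Clemens on rational curves on hypersurfaces, J. Differential Geom. \textbf{44} (1996), 200--213; correction, ibid. \textbf{49} (1998), 601--611.

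\end{thebibliography}}
\end{document}
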